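# Paying for the Last Epsilon: Tight Round Bounds for Factor-Two Vertex Cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the round complexity of a distributed 2-approximation of minimum vertex cover depends on the maximum degree $\Delta$. For fixed $\varepsilon>0$, the ratio $2+\varepsilon$ takes $\Theta(\log\Delta/\log\log\Delta)$ rounds, while the best bound for the ratio two in terms of $\Delta$ alone was $O(\Delta)$.

We achieve the ratio two, with weights and in CONGEST, in $O(\log\Delta)$ randomized rounds and in $O(\log\Delta+\log^*n)$ deterministic rounds. The algorithm follows the principle of rounding with slack of Amiri, Siebertz, and Wawrzyniak: a small saving in the rounding step absorbs the error of a fractional solver.

We also prove that $\Omega(\min\{\log\Delta,\sqrt{\log n}\})$ rounds are necessary, even for randomized LOCAL algorithms on unweighted bipartite graphs. The same construction gives the optimal trade-off between rounds and error for the ratio $2+\varepsilon$. Finally, deterministic algorithms whose running time is independent of $n$ need $\Omega(\Delta)$ rounds, which matches the algorithm of Åstrand and Suomela.

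## 1 Introduction

A vertex cover of a graph is a set of vertices that meets every edge. Sequentially, a cover of at most twice the minimum weight can be found in linear time [BE81]. The standard method raises values on the edges until every edge has an endpoint whose weight is used up. A network can quickly use up almost all of this weight, but using up all of it is much slower. For this reason the fastest known distributed algorithms give the ratio $2+\varepsilon$ instead of two.

We determine the cost of removing this error. The network is the input graph, with $n$ vertices and maximum degree at most $\Delta$. Messages have $O(\log n)$ bits in the CONGEST model and are unbounded in the LOCAL model.

**The factor-two question.** Kuhn, Moscibroda, and Wattenhofer [KMW16] proved that every constant ratio requires $\Omega(\log\Delta/\log\log\Delta)$ rounds. Bar-Yehuda, Censor-Hillel, and Schwartzman [BCS17] matched this bound for the ratio $2+\varepsilon$. Ben-Basat, Even, Kawarabayashi, and Schwartzman [BEKS19] did so even for $\varepsilon=2^{-(\log\Delta)^{0.99}}$.

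For the ratio two, the known bounds were much further apart. Åstrand and Suomela [AS10] needed $O(\Delta+\log^*W)$ rounds for weights up to $W$, and the algorithms of [KY11, BEKS19] needed $O(\log n)$ rounds. With unit weights, a maximal matching gave $O(\log\Delta+\operatorname{poly}\log\log n)$ randomized rounds [BEPS16]. To our knowledge, it was open whether $o(\Delta)+O(\log^*n)$ rounds suffice, and also whether the ratio two is any harder than $2+\varepsilon$. We answer both questions affirmatively.

### 1.1 An exact factor in logarithmic time

Let $\tau$ be the minimum weight of a fractional vertex cover.

**Theorem A.** *There is a constant $c>0$ such that a vertex cover of weight at most $(2-c/\Delta^2)\tau$ can be computed in CONGEST*

1. *deterministically in $O(\log\Delta+\log^*n)$ rounds, and*
2. *by a randomized algorithm in $O(\log\Delta)$ rounds. Its output is always a cover, and the weight bound holds both in expectation and with probability at least $1-1/\Delta$.*

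The proof also gives an exact factor $f$ for set cover with frequency at most $f$ (Corollary 5.4).

### 1.2 Matching lower bounds

We say that a randomized algorithm has *ratio* $\rho$ if at least one of the following guarantees holds on all instances:

- with probability at least $1/2$, it returns a cover of weight at most $\rho\cdot\mathrm{OPT}$;
- it always returns a cover, of expected weight at most $\rho\cdot\mathrm{OPT}$.

**Theorem B.** *Every randomized LOCAL algorithm with ratio two needs $\Omega(\min\{\log\Delta,\sqrt{\log n}\})$ rounds, even on unweighted bipartite graphs.*

Thus the randomized complexity is $\Theta(\log\Delta)$ whenever $\log\Delta\le\sqrt{\log n}$. The deterministic complexity is the same if also $\log\Delta\ge\log^*n$.

The next theorem describes the transition from $2+\varepsilon$ to two. Put
$$
\kappa(\Delta,\varepsilon)=\frac{\log\Delta}{\log\bigl(2+\log\Delta/\log(1/\varepsilon)\bigr)}\quad(\varepsilon>0),\qquad \kappa(\Delta,0)=\log\Delta .
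$$

**Theorem C.** *Let $\Delta$ be sufficiently large, $0\le\varepsilon\le(\log\Delta)^{-4}$, and $n\ge\Delta^{\log\Delta}$. The randomized round complexity of the ratio $2+\varepsilon$ is $\Theta(\kappa(\Delta,\varepsilon))$, in both LOCAL and CONGEST.*

For larger $\varepsilon\le1/2$ we have $\kappa=\Theta(\log\Delta/\log\log\Delta)$, and the bounds of [KMW16, BEKS19] already meet. For $\varepsilon\ge1/\Delta$ the upper bound in Theorem C is that of [BEKS19], so the theorem shows that their dependence on $\varepsilon$ is optimal.

### 1.3 Running times independent of the graph order

The term $\log^*n$ in the first part of Theorem A cannot be removed. Likewise, the success probability in the second part cannot be raised to $1-1/n$.

**Theorem D.** *For every $\Delta\ge6$ there is $n_0$ such that the following holds for all $n\ge n_0$. Every deterministic LOCAL algorithm with ratio two needs at least $\lfloor\Delta/2\rfloor-2$ rounds on unweighted bipartite graphs with $n$ vertices and maximum degree at most $\Delta$. The same holds for randomized algorithms that return a 2-approximation with probability at least $1-1/n$.*

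| Ratio and algorithms | Earlier lower bound | Earlier upper bound | This paper |
|---|---|---|---|
| $2$, randomized | $\Omega(\frac{\log\Delta}{\log\log\Delta})$ | $O(\Delta+\log^*W)$, $O(\log n)$ | $\Theta(\log\Delta)$ |
| $2$, deterministic | $\Omega(\frac{\log\Delta}{\log\log\Delta})$ | $O(\Delta+\log^*W)$, $O(\log n)$ | $\Omega(\log\Delta)$, $O(\log\Delta+\log^*n)$ |
| $2$, deterministic, unit weights, time independent of $n$ | $\Omega(\frac{\log\Delta}{\log\log\Delta})$ | $O(\Delta)$ | $\Theta(\Delta)$ |
| $2+\varepsilon$, $1/\Delta\le\varepsilon\le1/2$ | $\Omega(\frac{\log\Delta}{\log\log\Delta})$ | $O(\kappa)$ | $\Theta(\kappa)$ |

*Table 1. The lower bounds assume that $n$ is large enough in terms of $\Delta$.*

**Organization.** Section 2 explains the ideas, Section 3 discusses earlier work, and Section 4 fixes notation. Section 5 proves Theorem A, Section 6 proves Theorems B and C, and Section 7 proves Theorem D. Section 8 states what remains open.

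## 2 An intuitive overview

### 2.1 Where the saving comes from

Amiri, Siebertz, and Wawrzyniak [ASW26a] observed that if a rounding rule saves a fixed fraction of its output on every input, then the fractional solver may lose the same fraction. We use this principle with a saving of order $1/\Delta^2$. A saving this small is enough because the solver's running time grows only logarithmically with the inverse of its error.

The solver returns edge values and a cover $C$ of vertices whose weights are almost used up. The usual analysis charges every edge twice. A vertex $v\in C$ now gives one of two savings:

- If its neighbors outside $C$ are heavy, then its edges to them have substantial value and are charged only once.
- If these neighbors are light, then replacing $v$ by them makes the cover cheaper.

Replacements are safe when the replaced vertices are independent. We find an independent set that carries a fraction $\Omega(1/\Delta^2)$ of the possible gain. Together the two savings are proportional to the weight of $C$.

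### 2.2 Why the error must be paid for

Consider a bipartite graph whose sides have slightly different sizes. Taking all vertices is then worse than a 2-approximation, so an algorithm must omit some of them. We construct such a graph in which every vertex has many neighbors with the same local view as its own. An algorithm can then omit only very few vertices.

The vertices are grouped by binary words, and the degree of a vertex reveals the first letter of its word. Letter $i+1$ decides whether there are edges that change letter $i$. Reading $j$ letters therefore takes $j$ steps. Words that differ only in their last letter form classes of equal size on opposite sides, so the class of the empty word is exactly the surplus.

With words of length at most $r$, the surplus is about a $3^{-r}$ fraction of the graph, and degrees $2^{O(r)}$ suffice. This gives the logarithmic bound. A version with edge colors needs only degree $O(r)$. Its surplus is far too small to matter for a randomized algorithm, but it defeats deterministic algorithms by a Ramsey argument.

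## 3 Related work

**Exact factors from approximate solutions.** Rounding with slack was introduced in [ASW26a] for domination on classes that exclude a minor. The closest work on vertex cover is by the same authors [ASW26b], who obtained factor two on these classes in a constant number of rounds. They noted that threshold rounding has no slack for vertex cover. They instead combined a maximal fractional matching on the low-degree vertices with exchanges that replace an independent subset of the cover by its neighbors. We use the same exchange operation. In our setting, symmetry breaking turns it into a rule with slack on all graphs. A sequential predecessor is Hochbaum's removal of a color class from a half-integral solution [Hoc83].

**Local rounding.** Faour, Ghaffari, Grunau, Kuhn, and Rozhoň [FGGKR23] found an independent set with a fraction $\Omega(1/\Delta)$ of the total weight in $O(\log^2\Delta+\log^*n)$ deterministic rounds. Lemma 5.3 uses their potential of utility minus cost. It accepts a smaller fraction and schedules the rounding steps by a code, which saves a logarithmic factor in time.

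**Lower bounds for matchings.** Deterministic maximal matching needs $\Omega(\min\{\Delta,\log n/\log\log n\})$ rounds [BBHORS21], so Theorem A cannot be obtained that way. Khoury and Schild [KS25] proved a randomized lower bound of $\Omega(\min\{\log\Delta,\sqrt{\log n}\})$ for maximal matching, and Balliu, d'Amore, and Olivetti [BdO26] extended it to related problems. These bounds do not transfer to vertex cover. In particular, on a regular graph the whole vertex set is a 2-approximation.

Göös, Hirvonen, and Suomela [GHS17] proved that maximal fractional matching needs $\Omega(\Delta)$ rounds when the time is independent of $n$. This does not imply Theorem D, since a cover need not come with a fractional matching. Both of our constructions arose from dualizing their unfold-and-mix argument, which gives one unbalanced graph in place of a sequence of pairs of graphs. Geometric degree sequences and lifts of large girth come from [KMW16]. The passage to identifiers in Section 7 follows [NS95, GHS13].

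## 4 Notation and elementary proof tools

Logarithms have base two. Weights $w(v)$ are positive integers of $O(\log n)$ bits, and a function on vertices extends to sets by summation. The vertices know a degree bound $\Delta$ with $3\le\Delta\le n$ and a polynomial bound on their distinct identifiers.

An *edge packing* is a vector $y\ge0$ on the edges whose loads $y[v]=\sum_{e\ni v}y_e$ satisfy $y[v]\le w(v)$. Write $|y|=\sum_ey_e$. Weak duality gives $|y|\le\tau\le\mathrm{OPT}$.

In the lower bounds the vertices also know $n$, and the identifiers lie in $\{1,\dots,n^3\}$. We number the ports of each vertex by increasing identifier of the neighbor. The output of a vertex after $T$ rounds is then a function of its ball of radius $T+1$, labeled with identifiers and random bits. Output one means that the vertex joins the cover. We add isolated vertices to reach exactly $n$ vertices, which does not change the optimum.

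We use three classical results.

- A proper vertex coloring with $O(\Delta^2)$ colors can be computed in $O(\log^*n)$ rounds in which each vertex broadcasts only its current color [Lin92].
- For $M,g\ge3$, there is an $M$-regular graph of girth at least $g$ with at most $4M^{g-2}$ vertices [ES63].
- For $m,g\ge3$, there is a finite $m$-regular graph of girth at least $g$ in which every independent set contains at most a fraction $2\ln m/m$ of the vertices [Bol81].

**Lemma 4.1.** *Let $H$ be a bipartite multigraph of maximum degree at most $M\ge3$, and let $g\ge3$. There are a set $Q$ with $|Q|\le M^g$ and a simple graph on $V(H)\times Q$ of girth at least $g$ in which the edges at $(v,q)$ project bijectively onto the edges at $v$.*

*Proof.* The bipartite double cover of the graph from [ES63] is an $M$-regular graph $Q$ of girth at least $g$ with at most $8M^{g-2}\le M^g$ vertices. By König's theorem, both $H$ and $Q$ have proper edge colorings with $M$ colors. Join $(v,q)$ to $(v',q')$ when $vv'$ and $qq'$ are edges of the same color. Every color occurs at every vertex of $Q$, which gives the bijection. A cycle projects to a closed walk in $Q$ without immediate reversals, so it has length at least $g$. ∎

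## 5 The algorithm

### 5.1 The fractional solver

We state the solver for hypergraphs, with graphs as the case $f=2$.

**Theorem 5.1 ([BEKS19]).** *Consider a hypergraph with edges of size at most $f$ and degrees at most $\Delta$. Let $\alpha\ge2$ be an integer and $0<\beta\le1/(f+1)$. In $O(\log_\alpha\Delta+f\alpha\log(1/\beta))$ deterministic CONGEST rounds one can compute an edge packing $y$ and a cover $C$ with*
$$
y[v]\ge(1-\beta)w(v)\quad(v\in C),\qquad y_e\ge\frac{\min_{v\in e}w(v)}{2\Delta}\quad\text{for every edge }e. \tag{1}
$$

This is Algorithm MWHVC of [BEKS19] with its iteration bound for general $\alpha$. The second inequality holds because that algorithm starts from $y_e=\frac12\min_{v\in e}w(v)/\deg(v)$ and never decreases a value.

### 5.2 Rounding with slack

Let $y$ and $C$ satisfy (1) on a graph. For $v\in C$, put
$$
a(v)=w(N(v)\setminus C),\qquad g(v)=\max\{0,\,w(v)-a(v)\}.
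$$
We call $g(v)$ the *gain* of $v$, and let $C^+$ be the set of vertices of $C$ with positive gain. Given an independent set $I\subseteq C^+$, the rounding returns
$$
D=(C\setminus I)\cup N(I).
$$

**Lemma 5.2.** *The set $D$ is a vertex cover. Let $0<\eta\le1/(2\Delta)$ and $\beta\le\eta/2$. If $g(I)\ge\eta g(C)$, then $w(D)\le(2-\eta/2)\tau$. If $I$ is random and the hypothesis on $g(I)$ holds in expectation, then so does the conclusion.*

*Proof.* An edge with an endpoint in $I$ has its other endpoint in $N(I)$. Every other edge has an endpoint in $C\setminus I$. Thus $D$ is a cover, and
$$
w(D)\le w(C)-w(I)+a(I)=w(C)-g(I). \tag{2}
$$

For $v\in C$, the second inequality of (1) gives
$$
\sum_{u\in N(v)\setminus C}y_{uv}\ \ge\ \frac{\min\{w(v),a(v)\}}{2\Delta}\ =\ \frac{w(v)-g(v)}{2\Delta}.
$$
In the sum of the loads over $C$, an edge leaving $C$ is counted once and every other edge twice. Hence
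$$
(1-\beta)w(C)\le\sum_{v\in C}y[v]\le2|y|-\eta\bigl(w(C)-g(C)\bigr). \tag{3}
$$
When we insert (3) and $g(I)\ge\eta g(C)$ into (2), the total gain cancels:
$$
w(D)\le2|y|-(\eta-\beta)w(C)\le(2-\eta/2)\tau .
$$
The last step uses $|y|\le\tau\le w(C)$. For the final assertion, take expectations in (2). ∎

### 5.3 Choosing the exchanges

**Lemma 5.3.** *Suppose that a graph of maximum degree at most $\Delta$ has nonnegative integer vertex values $g(v)$ of $O(\log n)$ bits and a given proper coloring with $q\le\Delta^{O(1)}$ colors. Let $k$ be the least multiple of four with $2^k\ge\max\{q,\Delta^2\}$. In $O(k)$ deterministic rounds of $O(\log n)$-bit broadcasts one can find an independent set $I$ with $g(I)\ge2^{-k-1}g(V)$.*

*Proof.* **The schedule.** Consider words of length $k$ over an alphabet of size $256$. At most $2^k\cdot256^{3k/4}=2^{7k}$ of the $2^{8k}$ words agree with a given word in at least $k/4$ positions. A greedy choice therefore gives $2^k$ words, any two of which differ in at least $3k/4$ positions. Assign distinct words to the colors by a fixed rule.

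There are $256k$ time slots, one for each pair $(i,\sigma)$ of a position and a letter. A vertex is *active* in slot $(i,\sigma)$ if letter $i$ of its word is $\sigma$. Each vertex is active in $k$ slots. For each edge, there are at least $3k/2$ slots in which exactly one endpoint is active.

**The potential.** We maintain a set $U$, initially $V$. Let $s_v$ count the remaining slots in which $v$ is active, and let $s_{uv}$ count those in which exactly one of $u,v$ is active. Put
$$
\Phi=\sum_{v\in U}g(v)\,2^{-s_v}-\sum_{uv\in E(G[U])}\min\{g(u),g(v)\}\,2^{-s_{uv}} .
$$
The minima sum to at most $\Delta g(V)/2$, and $\Delta\le2^{k/2}$. Thus initially $\Phi\ge2^{-k-1}g(V)$.

In a slot, every active $v\in U$ computes its own term $A_v$ and the sum $B_v$ of the terms of its edges to inactive vertices of $U$. It leaves $U$ exactly when $A_v<B_v$, and it announces its decision. The contribution $A_v-B_v$ to $\Phi$ doubles if $v$ stays and vanishes if $v$ leaves, so it does not decrease. An edge with exactly one active endpoint occurs in exactly one sum $B_v$. The term of any other edge stays the same or vanishes. Therefore $\Phi$ never decreases.

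**The output.** After the last slot all exponents are zero. For every edge of $G[U]$, remove the endpoint of smaller value, breaking ties by color. The remaining set $I$ is independent, and $g(I)\ge\Phi$. After one exchange of values and colors, every slot needs one bit from each vertex. ∎

### 5.4 Combining the ingredients

*Proof of Theorem A.* For the deterministic algorithm, compute a coloring with $O(\Delta^2)$ colors and put $\eta=2^{-k-1}$, with $k$ as in Lemma 5.3. Then $\eta=\Theta(\Delta^{-2})$ and $\eta\le1/(2\Delta)$. Run the solver with $\alpha=2$ and $\beta=\eta/2$, which takes $O(\log\Delta)$ rounds. Compute the gains, apply Lemma 5.3 to the graph induced by $C^+$, and return $D$. Lemma 5.2 gives the bound.

For the randomized algorithm, every vertex chooses one of $2\Delta^2$ colors uniformly. Before applying Lemma 5.3, we discard from $C^+$ the vertices that share their color with a neighbor. The expected discarded gain is at most $g(C)/(2\Delta)$. By Markov's inequality, at least half of the gain remains with probability at least $1-1/\Delta$. The same is true in expectation. We can therefore use the preceding argument with $\eta=2^{-k-2}$. ∎

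### 5.5 Set cover with bounded frequency

Set cover with frequency at most $f$ is vertex cover in a hypergraph with edges of size at most $f$. The network is the incidence graph.

**Corollary 5.4.** *For $f\ge2$ and degrees at most $\Delta$, a cover of weight at most $f\tau$ can be computed in $O(f(\log(f\Delta)+\log^*n))$ deterministic CONGEST rounds.*

*Proof.* Call an edge $e$ *private* to $v$ if $e\cap C=\{v\}$. Let $a_e$ be the least weight in $e\setminus\{v\}$, or infinity if this set is empty. Define $a(v)$ as the sum of $a_e$ over the edges private to $v$, and define $g$ and $C^+$ as before.

Choose $I\subseteq C^+$ with no two vertices in a common edge. Replace each $v\in I$ by a cheapest other vertex of each of its private edges. The result is a cover that satisfies (2). A private edge is counted once in the loads of $C$, and it has $y_e\ge\min\{w(v),a_e\}/(2\Delta)$. Thus (3) holds with $f|y|$ in place of $2|y|$.

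The graph that joins vertices in a common edge has degree at most $f\Delta$. A broadcast round on it takes $O(f)$ rounds of the network. Coloring this graph and applying Lemma 5.3 gives $\eta=\Theta((f\Delta)^{-2})$. With $\alpha=2$ and $\beta=\eta/2$, the solver takes $O(f\log(f\Delta))$ rounds. ∎

## 6 The logarithmic lower bound

Fix integers $\alpha,r\ge2$, and put
$$
Y=\Bigl\lceil\alpha\Bigl(\frac{\alpha+1}{\alpha-1}\Bigr)^{r}\Bigr\rceil,\qquad d=2^{10}Y^2,\qquad M=d\alpha^r .
$$

**Proposition 6.1.** *If $\Delta\ge M$ and $n\ge M^{2r+3}$, then no randomized LOCAL algorithm with at most $r-2$ rounds has ratio $2+1/Y$ on unweighted bipartite graphs.*

### 6.1 An unbalanced bipartite graph

A *type* is a binary word $x$ of length $|x|\le r$. Write $\|x\|$ for its number of ones, $x^-$ for $x$ without its last letter, and $x\oplus i$ for $x$ with letter $i$ changed. When we refer to a letter $x_i$ or a prefix $x_{\le i}$, we pad $x$ with zeros to length $r$. Put
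$$
m(x)=M\alpha^{-\|x\|},\qquad \varphi(\varnothing)=M,\qquad \varphi(x)=m(x^-)/\alpha\quad(x\ne\varnothing).
$$
The neighbors are prescribed by three rules, in which all numbers are integers.

- **(E1)** For $|x|<r$, a vertex of type $x$ has $\varphi(x)$ neighbors of type $x0$. A vertex of type $x0$ has $(1-1/\alpha)m(x)$ neighbors of type $x$.
- **(E2)** For $1\le i<|x|$ with $x_{i+1}=1$, a vertex of type $x$ has $(1-1/\alpha)m(x_{\le i})$ neighbors of type $x\oplus i$.
- **(E3)** For $|x|=r$, a vertex of type $x$ has $\varphi(x)$ neighbors of type $x\oplus r$.

**Lemma 6.2.** *There is a bipartite graph $G$ of girth at least $2r+2$ with $n_G\le M^{2r+3}$ vertices that satisfies (E1)–(E3). A vertex of type $x$ has degree $m(x_1)\le M$, and*
$$
\mathrm{OPT}(G)\le(1-1/Y)\,n_G/2 .
$$

*Proof.* **Degrees.** For each $1\le i<|x|$, rule (E2) contributes $m(x_{\le i})-m(x_{\le i+1})$, which is zero when $x_{i+1}=0$. These contributions sum to $m(x_1)-m(x)$. The other two rules contribute $\varphi(x)$, and also $(1-1/\alpha)m(x^-)$ if $x$ ends in zero. In every case their total is $m(x)$.

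**Class sizes.** Take $\nu(x)$ vertices of type $x$, where
$$
\nu(\varnothing)=(\alpha-1)^r,\qquad \nu(x)=\alpha^{\|x^-\|+1}(\alpha-1)^{r-|x|}\quad(x\ne\varnothing).
$$
For each pair of adjacent types, both classes ask for the same total number of edges. In (E1), both totals are $M(\alpha-1)^{r-|x|}$. In (E2), the total at type $x$ is
$$
M(\alpha-1)^{r-|x|+1}\alpha^{\|x^-\|-\|x_{\le i}\|},
$$
which does not depend on $x_i$ because $i\le|x^-|$. In (E3), neither $\nu$ nor $\varphi$ depends on the last letter. Pairing the edge ends therefore gives a multigraph $H$ that satisfies the three rules.

**The surplus.** Every edge changes the number of zeros in the unpadded word by one, so the parity of this number is a bipartition. The types $x0$ and $x1$ have equally many vertices and lie on opposite sides. Hence the odd side has $(|V(H)|-\nu(\varnothing))/2$ vertices. Moreover,
$$
\frac{|V(H)|}{\nu(\varnothing)}=1+\sum_{s=1}^r\frac{2\alpha(\alpha+1)^{s-1}}{(\alpha-1)^s}=1+\alpha\Bigl(\Bigl(\frac{\alpha+1}{\alpha-1}\Bigr)^r-1\Bigr)\le Y .
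$$
The odd side is thus a cover with at most $(1-1/Y)|V(H)|/2$ vertices, and $|V(H)|\le Y\alpha^r\le M$. Apply Lemma 4.1 with $g=2r+2$. This preserves the three rules and the proportions of the types. ∎

### 6.2 What a vertex can see

Consider a locally finite graph whose vertices carry words of length $r$. We call it *admissible* if, for every $0\le j<r$, the length-$j$ prefixes at the neighbors of a vertex with word $x$ form the following multiset:

- $(1-1/\alpha)m(x_{\le i})$ copies of $(x\oplus i)_{\le j}$ for every $1\le i\le j$ with $x_{i+1}=1$, and
- $m(x_{\le j+1})$ copies of $x_{\le j}$.

This multiset depends only on $x_{\le j+1}$.

The graph $G$ with its padded types is admissible. Indeed, only the edges of (E2) with $i\le j$ change the first $j$ letters. A vertex has $m(x_1)-m(x_{\le j+1})$ such edges, and its degree is $m(x_1)$.

**Lemma 6.3.** *In admissible graphs of girth at least $2r+2$, the rooted ball of radius $r$ around a vertex is determined, up to isomorphism, by the word of that vertex.*

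*Proof.* The balls are trees. For an edge $uv$, let $B_j(u,v)$ be the rooted tree of depth $j$ that grows from $u$ away from $v$. We show for $j<r$ that it depends only on the length-$j$ prefixes at $u$ and $v$.

This is clear for $j=0$. The subtrees of $B_{j+1}(u,v)$ are the trees $B_j(u',u)$ with $u'\in N(u)\setminus\{v\}$. Admissibility determines the multiset of length-$j$ prefixes on $N(u)$ from the length-$(j+1)$ prefix at $u$. We remove the prefix at $v$ and apply induction.

Finally, the ball around $v$ consists of the trees $B_{r-1}(u,v)$ with $u\in N(v)$. The prefixes that determine them are given by the word at $v$. ∎

### 6.3 Few vertices can be omitted

Fix an algorithm with at most $r-2$ rounds, together with its parameters $n$ and $\Delta$. Give every vertex an independent uniform identifier from $\{1,\dots,n^3\}$ and its random bits. The output is a function of the labeled ball of radius $r-1$. We define it to be one if this ball contains a repeated identifier.

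Call a vertex *omitted* if it outputs zero and all its neighbors output one. This event depends only on the labeled ball of radius $r$, and two adjacent vertices are never both omitted.

**Lemma 6.4.** *Every vertex of $G$ is omitted with probability at most $1/(16Y)$.*

*Proof.* Let $p$ be the padded type of the vertex, so that $m(p)\ge d$. By [Bol81], there is an $m(p)$-regular graph $Q$ of girth at least $2r+2$ whose independent sets contain at most a fraction
$$
\frac{2\ln m(p)}{m(p)}\le\frac2{\sqrt d}=\frac1{16Y}
$$
of its vertices. Give every vertex of $Q$ the word $p$.

We attach trees to $Q$ so that every vertex with word $x$ has exactly the following neighbors:

- $m(x)$ neighbors with word $x$, and
- $(1-1/\alpha)m(x_{\le i})$ neighbors with word $x\oplus i$ for each $1\le i<r$ with $x_{i+1}=1$.

To do so, repeatedly add the missing neighbors as new vertices. The parent of a new vertex is one of its prescribed neighbors, because changing letter $i$ does not change letter $i+1$.

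The resulting infinite graph has girth at least $2r+2$. It is admissible by the same telescoping sum as before. By Lemma 6.3, every vertex of $Q$ has the same ball of radius $r$ as the given vertex of $G$.

Label this graph randomly and evaluate the same output function. All vertices of $Q$ are omitted with the probability that we want to bound. The omitted vertices of $Q$ always form an independent set, so this probability is at most $1/(16Y)$. ∎

*Proof of Proposition 6.1.* Add isolated vertices to $G$ to reach $n$ vertices, and let $X$ count the omitted vertices of $G$. The identifiers are distinct with probability at least $1/2$. By Lemma 6.4, some fixed assignment of distinct identifiers therefore has $\mathbb EX\le n_G/(8Y)$.

If the output is a cover, every vertex of $G$ outside it is omitted, so its size is at least $n_G-X$. Lemma 6.2 gives
$$
(2+1/Y)\,\mathrm{OPT}(G)<\bigl(1-1/(2Y)\bigr)n_G .
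$$
A cover with ratio $2+1/Y$ thus requires $X>n_G/(2Y)$, which has probability at most $1/4$. If the output is always a cover, its expected size is at least $(1-1/(8Y))n_G$, which is also too large. ∎

### 6.4 Choosing the parameters

*Proof of Theorem B.* Take $\alpha=2$, so that $Y=2\cdot3^r$ and $M=2^{12}\cdot18^r$. For $r\ge3$ we have $M\le2^{10r}$ and $M^{2r+3}\le2^{100r^2}$. Apply Proposition 6.1 with $r=\lfloor\min\{\log\Delta,\sqrt{\log n}\}/10\rfloor$. ∎

*Proof of Theorem C.* Put $L=\log\Delta$, $E=\log(1/\varepsilon)$, and $\lambda=L/E$, with $E=\infty$ and $\lambda=0$ when $\varepsilon=0$. Then $\kappa=L/\log(2+\lambda)$ and $E\ge4\log L$.

**Upper bound.** If $\lambda\le1$, then $\kappa=\Theta(L)$ and Theorem A applies. Otherwise run the solver with $\alpha=\lceil\sqrt{2+\lambda}\,\rceil$ and $\beta=\varepsilon/(2+\varepsilon)$. Its cover has weight at most $2|y|/(1-\beta)\le(2+\varepsilon)\tau$. The number of rounds is
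$$
O(L/\log\alpha+\alpha E)=O(\kappa+L/\sqrt\lambda)=O(\kappa).
$$

**Lower bound.** Take $\alpha=\lceil2+\lambda\rceil\le L$ and $r=\lfloor L/(20\log\alpha)\rfloor$. For large $\Delta$, we have $r-2=\Omega(\kappa)$. Since $\log\frac{\alpha+1}{\alpha-1}\le6/\alpha$,
$$
\log Y\le1+\log L+0.3\,L/\alpha .
$$
Using $L/\alpha\le E$ gives $\log Y\le E$, and hence $\varepsilon\le1/Y$. Using $\alpha\ge2$ gives
$$
\log M=10+2\log Y+r\log\alpha\le12+2\log L+0.35\,L\le L .
$$
Finally $2r+3\le L$, so $M^{2r+3}\le\Delta^L\le n$. Proposition 6.1 applies. ∎

## 7 A linear lower bound

Put $k=\lfloor\Delta/2\rfloor\ge3$ and $t=k-2$, and write $[k]=\{1,\dots,k\}$. In Section 6, each one in a word reduced the number of available edges by a factor $\alpha$. We now let it remove at most one edge color.

### 7.1 An unbalanced graph with edge colors

In a properly edge-colored multigraph, a sequence of colors can be *followed* from a vertex if some walk from that vertex has this color sequence.

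**Lemma 7.1.** *There is a bipartite multigraph $H$ with $h$ vertices and a proper edge coloring by $[k]$ such that one side has $(h-1)/2$ vertices. Moreover, every vertex $z$ has a neighbor $z'$ such that the same color sequences of length at most $t$ can be followed from $z$ and from $z'$.*

*Proof.* Put $r=k-1$. The vertices are the words $z=(c_1,b_1)\cdots(c_s,b_s)$ with $0\le s\le r$, colors $c_i\in[k]$, and bits $b_i$. Now $z\oplus i$ changes the bit $b_i$, and prefixes are not padded.

Define color sets $F(z)\subseteq\Lambda(z)$ by $F(\varnothing)=\Lambda(\varnothing)=[k]$ and
$$
\Lambda(z(c,0))=\Lambda(z),\qquad \Lambda(z(c,1))=F(z(c,0))=F(z(c,1))=\Lambda(z)\setminus\bigl(\{c\}\cap F(z)\bigr).
$$
Then $|F(z)|\ge k-|z|\ge1$, and $F(z)$ does not depend on the last bit of $z$. There are three kinds of edges.

- **(C1)** For $|z|<r$ and $c\in F(z)$, an edge of color $c$ joins $z$ and $z(c,0)$.
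- **(C2)** For $1\le i<|z|$ with $b_{i+1}=1$ and $c_{i+1}\in F(z_{\le i})$, an edge of color $c_{i+1}$ joins $z$ and $z\oplus i$.
- **(C3)** For $|z|=r$ and $c\in F(z)$, an edge of color $c$ joins $z$ and $z\oplus r$.

The last two rules describe the same edge from both ends, because $F$ ignores the last bit.

**The coloring and the sides.** At a vertex $z$, the edge of (C2) for position $i$ exists exactly when $\Lambda(z_{\le i})\setminus\Lambda(z_{\le i+1})$ is nonempty, and it has the color in this set. The edge to $z^-$ corresponds in the same way to $\Lambda(z)\setminus F(z)$. The other edges use each color of $F(z)$ once. Hence the coloring is proper. All colors occur at $z$, except that $c_1$ is missing when $b_1=1$.

The parity of the number of zero bits is a bipartition. Changing the last bit pairs the nonempty words across it, so the odd side has $(h-1)/2$ vertices.

**The views.** Obtain $\pi_j(z)$ by keeping at most the first $j$ letters of $z$ and then deleting all trailing letters with bit zero. We claim for $j<r$ that $\pi_{j+1}(z)$ determines the colors at $z$ and the value of $\pi_j$ at the neighbor along each color.

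The colors are determined by the description above. An edge of (C2) with $i\le j$ requires $b_{i+1}=1$, so the first $i+1$ letters of $z$ belong to $\pi_{j+1}(z)$. Its presence and its color are therefore determined, and its other end has the value $\pi_j(\pi_{j+1}(z)\oplus i)$. Every other edge preserves $\pi_j$. This proves the claim.

By induction, $\pi_j(z)$ determines which color sequences of length at most $j$ can be followed from $z$. An edge with a color in $F(z)$ preserves $\pi_{r-1}=\pi_t$, and its other end is the required neighbor. ∎

### 7.2 Hiding the identifiers

We use a group with large girth, an invariant order, and slow growth. The construction is Magnus's [Mag35].

Take integer polynomials in noncommuting variables $X_1,\dots,X_k$, with all monomials of degree greater than $\ell=2t+1$ set to zero. Let $\Gamma$ be the group generated by the units $g_c=1+X_c$. Let $\Gamma_R$ be the set of products of at most $R$ factors $g_c^{\pm1}$.

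**Lemma 7.2.** *No nonempty reduced word of length at most $\ell$ equals one in $\Gamma$. The group has a linear order that is invariant under left multiplication. The size of $\Gamma_R$ is bounded by a polynomial in $R$.*

*Proof.* Write a reduced word as $g_{c_1}^{e_1}\cdots g_{c_s}^{e_s}$, with $e_i\ne0$, $c_i\ne c_{i+1}$, and $s\le\ell$. Its coefficient at $X_{c_1}\cdots X_{c_s}$ is $e_1\cdots e_s\ne0$.

Order the monomials by degree and then lexicographically. Put $\gamma<\gamma'$ if the first nonzero coefficient of $\gamma'-\gamma$ is positive. Elements of $\Gamma$ have constant term one, so multiplication by them preserves the part of lowest degree and hence the order.

Each $g_c^{\pm1}$ has coefficients in $\{0,\pm1\}$. The coefficients of an element of $\Gamma_R$ therefore have absolute value at most $R^\ell$. Since the number of monomials is fixed, the growth is polynomial. ∎

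*Proof of Theorem D.* **The graph.** On $V(H)\times\Gamma$, join $(z,\gamma)$ to $(z',\gamma g_c)$ and to $(z',\gamma g_c^{-1})$ whenever $zz'$ is an edge of color $c$. This graph is bipartite and has maximum degree at most $2k\le\Delta$. By Lemma 7.2 it is simple and has girth greater than $2t+1$. Order its vertices by their second coordinates, breaking ties arbitrarily.

The ball of radius $t$ around $(z,\gamma)$ is a tree. It has one vertex for each reduced word $u$ of length at most $t$ whose colors can be followed from $z$. This vertex has second coordinate $\gamma u$. These coordinates are distinct, and their order does not depend on $\gamma$. By Lemma 7.1, every vertex therefore has a neighbor whose ordered rooted ball is isomorphic to its own.

Polynomial growth gives an $R$ with
$$
(h-1)\,|\Gamma_{R+t+1}|<h\,|\Gamma_R| .
$$
Let $G$ be the subgraph induced by $V(H)\times\Gamma_{R+t+1}$. Its odd side is a cover, so $2\,\mathrm{OPT}(G)<h|\Gamma_R|$. The vertices of $V(H)\times\Gamma_R$ and their neighbors keep their full balls of radius $t$ in $G$.

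**The identifiers.** Consider a deterministic algorithm with at most $t-1$ rounds on graphs with $n$ vertices. Its outputs depend on balls of radius $t$. Let $s$ be the largest size of such a ball in $G$.

Color each $s$-element set of identifiers by a vector with one entry for each ordered rooted ball of $G$. The entry is the output at the root when the ball receives the smallest identifiers of the set in increasing order. The number of colors is bounded independently of $n$ and of the algorithm. By Ramsey's theorem, there is $n_1=n_1(\Delta)$ such that $\{1,\dots,n_1\}$ contains a homogeneous set of size $|V(G)|+s$.

Let $n\ge n_1$. Assign the smallest $|V(G)|$ members of the homogeneous set to $G$ in increasing order. Give the remaining identifiers up to $n$ to isolated vertices. The identifiers of each ball form an initial segment of an $s$-element subset of the homogeneous set. The output at a vertex of $G$ therefore depends only on its ordered ball.

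Every vertex of $V(H)\times\Gamma_R$ now has a neighbor with the same output. If the output is a cover, it contains all these vertices, and its size is at least $h|\Gamma_R|>2\,\mathrm{OPT}(G)$. Thus at least $t=\lfloor\Delta/2\rfloor-2$ rounds are necessary.

**Small failure probability.** For a randomized algorithm, attach the random bits to the identifiers. Every outcome gives a deterministic algorithm, which fails on one of at most $2^{n_1}$ increasing assignments of identifiers from $\{1,\dots,n_1\}$ to $G$. Some fixed assignment therefore fails with probability at least $2^{-n_1}$. Taking $n_0=2^{n_1}+1$ proves both assertions. ∎

## 8 Limits of the method

The bounds above settle the dependence on $\Delta$, but not the complexity for every pair $(n,\Delta)$.

**Open problems.**

1. Our lower bounds need large girth, so they stop at $\sqrt{\log n}$. What is the complexity of the ratio two in terms of $n$ alone? For the ratio $2+\varepsilon$ with fixed $\varepsilon$, Davies-Peck [Dav26] showed that $O(\log n/(\log\log n)^2)$ randomized LOCAL rounds suffice, so the degree does not determine the complexity in dense graphs.
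2. For unit weights, Theorem A and [AS10] give $O(\min\{\Delta,\log\Delta+\log^*n\})$ deterministic rounds. We match this when $\log^*n\le\log\Delta\le\sqrt{\log n}$ and when $n\ge n_0(\Delta)$. Is it also optimal in the range between these two cases?
3. For unbounded frequency $f$, is the linear dependence on $f$ in Corollary 5.4 necessary?

## References

- [AS10] M. Åstrand, J. Suomela. Fast distributed approximation algorithms for vertex cover and set cover in anonymous networks. SPAA 2010.
- [ASW26a] S. Amiri, S. Siebertz, W. Wawrzyniak. Paying for fractional error: tight constant-round approximation of covering problems with short broadcasts. arXiv:2611.02057.
- [ASW26b] S. Amiri, S. Siebertz, W. Wawrzyniak. An exact local factor two for vertex cover in graphs excluding a minor. arXiv:2612.00243.
- [BBHORS21] A. Balliu, S. Brandt, J. Hirvonen, D. Olivetti, M. Rabie, J. Suomela. Lower bounds for maximal matchings and maximal independent sets. J. ACM, 2021.
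- [BCS17] R. Bar-Yehuda, K. Censor-Hillel, G. Schwartzman. A distributed $(2+\varepsilon)$-approximation for vertex cover in $O(\log\Delta/\varepsilon\log\log\Delta)$ rounds. J. ACM, 2017.
- [BdO26] A. Balliu, F. d'Amore, D. Olivetti. Distributed lower bounds via automatic self-reduction. arXiv:2609.34753.
- [BE81] R. Bar-Yehuda, S. Even. A linear-time approximation algorithm for the weighted vertex cover problem. J. Algorithms, 1981.
- [BEKS19] R. Ben-Basat, G. Even, K. Kawarabayashi, G. Schwartzman. Optimal distributed covering algorithms. arXiv:1902.09377.
- [BEPS16] L. Barenboim, M. Elkin, S. Pettie, J. Schneider. The locality of distributed symmetry breaking. J. ACM, 2016.
- [Bol81] B. Bollobás. The independence ratio of regular graphs. Proc. Amer. Math. Soc., 1981.
- [Dav26] P. Davies-Peck. Distributed approximate maximum matching and minimum vertex cover via generalized graph decomposition. arXiv:2605.13264.
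- [ES63] P. Erdős, H. Sachs. Reguläre Graphen gegebener Taillenweite mit minimaler Knotenzahl. Wiss. Z. Univ. Halle, 1963.
- [FGGKR23] S. Faour, M. Ghaffari, C. Grunau, F. Kuhn, V. Rozhoň. Local distributed rounding: generalized to MIS, matching, set cover, and beyond. SODA 2023; arXiv:2209.11651.
- [GHS13] M. Göös, J. Hirvonen, J. Suomela. Lower bounds for local approximation. J. ACM, 2013.
- [GHS17] M. Göös, J. Hirvonen, J. Suomela. Linear-in-$\Delta$ lower bounds in the LOCAL model. Distributed Computing, 2017; arXiv:1304.1007.
- [Hoc83] D. S. Hochbaum. Efficient bounds for the stable set, vertex cover and set packing problems. Discrete Appl. Math., 1983.
- [KMW16] F. Kuhn, T. Moscibroda, R. Wattenhofer. Local computation: lower and upper bounds. J. ACM, 2016.
- [KS25] S. Khoury, A. Schild. Round elimination via self-reduction: randomized lower bounds for distributed maximal matching. FOCS 2025.
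- [KY11] C. Koufogiannakis, N. E. Young. Distributed algorithms for covering, packing and maximum weighted matching. Distributed Computing, 2011.
- [Lin92] N. Linial. Locality in distributed graph algorithms. SIAM J. Comput., 1992.
- [Mag35] W. Magnus. Beziehungen zwischen Gruppen und Idealen in einem speziellen Ring. Math. Ann., 1935.
- [NS95] M. Naor, L. Stockmeyer. What can be computed locally? SIAM J. Comput., 1995.
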